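\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfns}[pro]{Definitions}
\newtheorem{rmkk}[pro]{Remark}
\newtheorem{rmkks}[pro]{Remarks}

\newcommand{\hh}{\mathcal{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\netext}{\operatorname{netext}}

\title[The tunnel number of a connected sum]
{The range of the tunnel number of a connected sum of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given integers $t_1\ge t_2\ge 1$ and $t$, we prove that there are knots
$K_1,K_2\subset S^3$ with $t(K_i)=t_i$ and $t(K_1\#K_2)=t$ if and only if
$\max\{t_1,t_2+1\}\le t\le t_1+t_2+1$. (Here $t(\cdot)$ is the tunnel
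number.) For $n\ge2$ non-trivial summands whose tunnel numbers add up to $T$,
the possible values are exactly the integers from $\max\{n,(T+1)/2\}$ to
$T+n-1$. The supremum of the degeneration ratio is $1/2$, even for prime
knots. We also give a criterion for additivity of Heegaard genus that makes no
assumption about essential surfaces.
\end{abstract}
\maketitle

\section{Introduction and statements of results}
\label{sec:intro}

For a knot $K\subset S^3$ let $E(K)$ be its exterior and $t(K)$ its tunnel
number. The Heegaard genus of the exterior is $g(E(K))=t(K)+1$. Let
$K_1,\dots,K_n$ be non-trivial knots, and write $t_i=t(K_i)$ and
$T=\sum_{i=1}^n t_i$. Each connected sum requires at most one extra tunnel, so
\begin{equation}
\label{eq:upper}
t(\#_{i=1}^n K_i)\le T+n-1.
\end{equation}
Equality means that the Heegaard genus of the exteriors is additive. Pairs with
this property were found in \cite{MR} and \cite{MSY}. Kobayashi and Rieck
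\cite{KR} proved that equality occurs for every $n$ and every choice of
$t_1,\dots,t_n$, and used this to disprove Morimoto's Conjecture
\cite[Conjecture~1.5]{Mo3}. The subject of this paper is the set of \emph{all}
values of the left side of~(\ref{eq:upper}).

Morimoto \cite{Mo2} discovered that the value can be less than $T$, and
Kobayashi \cite{Ko} that it can be less by any amount; see \cite{LQ} for prime
summands. Scharlemann and Schultens \cite{SS2} measured the loss by the
\emph{degeneration ratio} $1-t(\#_{i=1}^nK_i)/T$. The largest ratio for knots
that we know of in the literature is $2/5$, attained by Nogueira \cite{No} with
tunnel numbers $3$ and $2$ (compare \cite{Mo4}). For links, Schirmer \cite{Sc1}
obtained ratios approaching $3/7$.

In the other direction, Scharlemann and Schultens proved that
$t(\#_{i=1}^nK_i)\ge n$ \cite{SS1}. For prime summands they also obtained the
lower bound $T/3$, which improves to $2T/5$ if no summand is a 2-bridge knot
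\cite{SS2}. Taylor and Tomova \cite{TT} strengthened the first of these bounds
in the presence of m-small summands. Schirmer \cite[Theorem~4.1]{Sc2} proved
that for all knots $K,K'\subset S^3$,
\begin{equation}
\label{eq:schirmer}
t(K\#K')\ge\max\{t(K),t(K')\}.
\end{equation}

Our main theorem improves both the bounds and the examples.

\begin{thm}
\label{thm:main}
Let $n\ge2$ and $t_1\ge\dots\ge t_n\ge1$ be integers, and let $T=\sum_i t_i$.
\begin{enumerate}
\item Any knots $K_1,\dots,K_n$ with $t(K_i)=t_i$ satisfy
$$\max\Big\{n,\ t_1,\ \frac{T+1}{2}\Big\}\le t(\#_{i=1}^nK_i)\le T+n-1.$$
\item For $Q\subset\{1,\dots,n\}$ set
$$\delta(Q)=\min\Big\{\sum_{i\in Q}(t_i-1),\ \sum_{i\notin Q}t_i\Big\}.$$
For every $Q$ and every integer $t$ with $T-\delta(Q)\le t\le T+n-1$, there are
knots $K_1,\dots,K_n$ with $t(K_i)=t_i$ and $t(\#_{i=1}^nK_i)=t$.
\end{enumerate}
\end{thm}

The theorem of \cite{KR} realizes the endpoint $t=T+n-1$. For two summands we
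get a complete answer.

\begin{cor}
\label{cor:two}
Let $t_1\ge t_2\ge1$ and $t$ be integers. There are knots $K_1,K_2$ with
$t(K_1)=t_1$, $t(K_2)=t_2$ and $t(K_1\#K_2)=t$ if and only if
$$\max\{t_1,\ t_2+1\}\le t\le t_1+t_2+1.$$
More generally, if $n\geq2$ and $t_1\ge t_2+\dots+t_n$, then every integer
allowed by Theorem~\ref{thm:main}~(1) occurs.
\end{cor}

\begin{proof}
Put $T'=t_2+\dots+t_n$. Then $T-\delta(\{1\})=\max\{t_1,T'+1\}$. This equals
$t_1$ if $t_1>T'$, and it equals $\lceil(T+1)/2\rceil$ if $t_1=T'$. In both
cases parts (1) and (2) of the theorem give the same interval.
\end{proof}

The answer is also complete for any number of summands when their total tunnel
number is prescribed.

\begin{cor}
\label{cor:total}
Let $T\ge n\ge2$ and $t$ be integers. There are non-trivial knots
$K_1,\dots,K_n$ with $\sum_it(K_i)=T$ and $t(\#_{i=1}^nK_i)=t$ if and only if
$$\max\Big\{n,\ \frac{T+1}{2}\Big\}\le t\le T+n-1.$$
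\end{cor}

\begin{proof}
Necessity is Theorem~\ref{thm:main}~(1). If $t\ge T$, apply part (2) to any
$t_i$ with sum $T$. Otherwise put $d=T-t$ and $T'=\max\{n-1,d\}$. The
hypotheses give $T'\le t-1$, so $t_1=T-T'$ is at least $d+1$. Write $T'$ as a
sum of $n-1$ positive integers $t_2,\dots,t_n$. Then $\delta(\{1\})\ge d$, and
part (2), in which the order of the $t_i$ is irrelevant, applies.
\end{proof}

Thus the degeneration ratio is always less than $1/2$, and for each $n\geq2$
its supremum is $1/2$. The supremum is the same for pairs of prime knots:

\begin{thm}
\label{thm:prime}
For every $k\ge2$ there are prime knots $K_1,K_2$ with $t(K_1)=t(K_2)=k$ and
$t(K_1\#K_2)=k+1$.
\end{thm}

The lower bound in Theorem~\ref{thm:main} comes from bridge positions of the
summands. For $b\ge1$, a knot has a \emph{$(g,b)$ position} if it meets each
handlebody of a genus $g$ Heegaard splitting of $S^3$ in $b$ simultaneously
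boundary parallel arcs. As in \cite{KR}, a $(g,0)$ position means that
$g(E(K))\le g$. We use the following standard facts.
\begin{enumerate}
\item[(P1)] A $(g,b)$ position gives a $(g,b+1)$ position and, if $b\ge1$, a
$(g+1,b-1)$ position. In particular it gives $t(K)\le g+b-1$.
\item[(P2)] A $(g,b)$ position of $K$ and a $(g',b')$ position of $K'$, with
$b,b'\ge1$, give a $(g+g',b+b'-1)$ position of $K\#K'$.
\end{enumerate}

\begin{thm}
\label{thm:positions}
Let $K_1,\dots,K_n$ be non-trivial knots and $t=t(\#_{i=1}^nK_i)$. There are
integers $g_i\ge0$ and $e_i\ge1$ with
$$\sum_{i=1}^n g_i\le t+1,\qquad \sum_{i=1}^n e_i\le t,$$
such that $K_i$ has a $(g_i,e_i)$ position if $g_i\ge1$, and a $(0,e_i+1)$
position if $g_i=0$.
\end{thm}

Morimoto conjectured that Heegaard genus is additive for a pair of knots unless
one of them has a $(t(K_i),1)$ position. Theorem~\ref{thm:positions} shows that
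this becomes true for all knots once the bridge number $1$ is replaced by
$T-1$.

\begin{cor}
\label{cor:additive}
Let $K_1,\dots,K_n$ be non-trivial knots, $n\ge2$, and let $T=\sum_it(K_i)$. If
no $K_i$ has a $(t(K_i),T-1)$ position, then
$$g(E(\#_{i=1}^nK_i))=\sum_{i=1}^ng(E(K_i)).$$
If every $K_i$ has tunnel number one, this equality holds if and only if no
$K_i$ has a $(1,n-1)$ position.
\end{cor}

\begin{proof}
Suppose equality fails, so that $t\le T+n-2$ in the notation of
Theorem~\ref{thm:positions}. Then $\sum g_i<\sum(t(K_i)+1)$, and so
$g_i\le t(K_i)$ for some $i$. Also $e_i\le t-(n-1)\le T-1$. By (P1), $K_i$ has
a $(\max\{g_i,1\},e_i)$ position, and hence a $(t(K_i),T-1)$ position.

For the converse, suppose all tunnel numbers are one and $K_1$ has a $(1,n-1)$
position. Glue the other $n-1$ exteriors to $E(K_1)$ along the annuli around
the $n-1$ arcs on one side of the Heegaard torus. Lemma~\ref{lem:count} below
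gives $t\le 2n-2$, so equality fails.
\end{proof}

\begin{rmkks}
\label{rmks}
\begin{enumerate}
\item The additivity criterion in \cite{KR} excludes $(t(K_i),n-1)$ positions,
and also excludes essential surfaces of small complexity in the $E(K_i)$.
Corollary~\ref{cor:additive} has no condition on surfaces. For two knots of
tunnel number one it is known from \cite{Mo1}. Related results for m-small
knots are in \cite{Mo3} and \cite{KR3}, and the converse direction is the
argument of Kobayashi and Rieck behind \cite[Proposition~1.7]{KR2}.
\item For $n=2$, Inequality~(\ref{eq:schirmer}) already gives the lower bound
$T/2$. What is new there is that $t(K_1)=t(K_2)=t(K_1\#K_2)$ is impossible, and
that all remaining values occur.
\item When $n\ge3$ and each $t_i$ is prescribed, we determine the range in the
cases of Corollary~\ref{cor:two} and Remark~\ref{rmk:equal}, but not in
general. For three knots of tunnel number $3$, for example, the values
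$6,\dots,11$ occur and we leave the value $5$ undecided. We also do not claim
that every triple in Corollary~\ref{cor:two} is realized by prime knots.
\end{enumerate}
\end{rmkks}

\medskip

\noindent{\bf Outline.} In Section~\ref{sec:positions} we prove
Theorem~\ref{thm:positions}. Taylor and Tomova \cite{TT} provide a multiple
bridge surface for each summand, and we bound the cost of turning it into a
single bridge surface. In Section~\ref{sec:knots} we construct knots $K(k,m)$
of tunnel number $k$ whose tunnel number is unchanged by adding $k-1$ two-bridge
summands. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and
Theorem~\ref{thm:prime} in Section~\ref{sec:prime}.

\section{Bridge positions of the summands.}
\label{sec:positions}

The following notions are due to Taylor and Tomova \cite[Section~2]{TT}, who
call our bodies \emph{v.p.-compressionbodies}. We use their description by
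handles.

\begin{dfns}
\label{dfns}
\begin{enumerate}
\item A \emph{piece} is one of the following. A \emph{product piece} is
$F\times[0,1]$, with $F$ a closed connected orientable surface, containing
finitely many vertical arcs; its negative boundary is $F\times\{0\}$ and its
positive boundary is $F\times\{1\}$. A \emph{ball piece} is a ball, either empty
or containing one unknotted arc; all of its boundary is positive.
\item A \emph{body} is a connected orientable 3-manifold $C$, together with a
1-manifold in it, obtained from pieces by attaching 1-handles to their positive
boundaries. Each handle is either \emph{empty}, with feet that miss the arcs,
or \emph{cored}. The core of a cored handle belongs to the 1-manifold, and each
foot meets the arcs in one endpoint, at its center. We write $\partial_-C$ for
the union of the negative boundaries and $\partial_+C$ for the rest of
$\partial C$. A \emph{ghost arc} is a component of the 1-manifold with both
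endpoints on $\partial_-C$.
\item A \emph{multiple bridge surface} $\hh$ for a knot $K$ is a disjoint union
of closed connected surfaces, each called \emph{thick} or \emph{thin}, that
cuts $(S^3,K)$ into bodies. A thick surface is $\partial_+$ of both adjacent
bodies, and a thin surface lies in $\partial_-$ of both.
\item For a closed connected surface $S$ put $\ext(S)=g(S)-1+|S\cap K|/2$. The
\emph{net genus} and \emph{net extent} of $\hh$ are
$$g(\hh)=\sum_{\rm thick}g(H)-\sum_{\rm thin}g(F),\qquad
e(\hh)=\sum_{\rm thick}\ext(H)-\sum_{\rm thin}\ext(F).$$
\end{enumerate}
\end{dfns}

Closed surfaces in $S^3$ separate. Hence $e(\hh)$ is an integer, and the thick
and thin surfaces are the vertices and edges of a tree.

\begin{pro}[Taylor and Tomova \cite{TT}]
\label{pro:tt}
Let $K$ be a non-trivial knot with $s$ prime factors. The factors have multiple
bridge surfaces $\hh_1,\dots,\hh_s$ such that $e(\hh_j)\ge1$,
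$\sum_j e(\hh_j)\le t(K)$ and $\sum_j g(\hh_j)\le t(K)+1$.
\end{pro}

\begin{proof}
We explain how to read this from \cite{TT}. There $\netext_x(K)$ is the minimum
of $e(\hh)$ over reduced, oriented multiple bridge surfaces whose net Euler
characteristic is at most $x$. In $S^3$ the net Euler characteristic is
$2g(\hh)-2$. Put $t=t(K)$. A minimal genus Heegaard surface of $E(K)$ has net
genus $t+1$ and net extent $t$, and the moves that make it reduced increase
neither number \cite[Section~3]{TT}. So $\netext_{2t}(K)\le t$.

The Additivity Theorem of \cite{TT} states that for $x\ge-2$ the prime factors
$K'_j$ satisfy $\netext_x(K)=\sum_j\netext_{x_j}(K'_j)$ for some integers $x_j$
with $\sum x_j\le x-2(s-1)$. Take $x=2t$, and let $\hh_j$ realize
$\netext_{x_j}(K_j')$. Then $\sum e(\hh_j)\le t$ and
$\sum(2g(\hh_j)-2)\le 2t-2(s-1)$, which are the two inequalities. Finally,
\cite{TT} shows that the net extent of a knot in $S^3$ is non-negative and
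vanishes only for the unknot.
\end{proof}

\begin{lem}
\label{lem:normal}
Every body has a description in which each cored handle either has both feet
on product pieces, and so lies on a ghost arc, or has both feet on the same
ball piece, and so lies on a closed component of the 1-manifold.
\end{lem}

\begin{proof}
If a cored handle joins a ball piece to a different piece, the union of the
three is a single piece, homeomorphic to that other piece. So a description
with the fewest cored handles has the required form.
\end{proof}

The next lemma is a relative form of amalgamation \cite{Su}. For amalgamation
of bridge surfaces, and the role of ghost arcs as an obstruction to it, see
also \cite{Ta} and \cite{TT2}.

\begin{lem}
\label{lem:amalgamate}
Let $F$ be a thin surface with adjacent bodies $C$ and $C_1$. Let $D$ and $D_1$
be the bodies on the other sides of $H=\partial_+C$ and $H_1=\partial_+C_1$.
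Suppose that $\partial_-C_1=F$, that $\partial_-D_1=\emptyset$, and that $C_1$
has no ghost arc. Then $F$, $H$ and $H_1$ can be replaced by one thick surface
$H'$, without changing the net genus or the net extent. One body bounded by
$H'$ is obtained from $C$ by substituting $D_1$ for the product piece at $F$.
The other is obtained from $D$ by adding ball pieces and handles, where every
new handle with a foot on $D$ is empty.
\end{lem}

\begin{proof}
Write $C=(F\times[0,1])\cup\Lambda$ and $C_1=(F\times[-1,0])\cup\Lambda_1$,
where $\Lambda$ and $\Lambda_1$ consist of the handles and the remaining
pieces. Let $\Omega,\Omega_1\subset F$ be the projections of the feet of these
handles. Both are disjoint unions of disks, and each disk of $\Omega$ contains
at most one point of $K$. By Lemma~\ref{lem:normal} we may assume that every
handle of $C_1$ with a foot on $F\times\{-1\}$ is empty, so that $\Omega_1$
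misses $K$. After shrinking the disks and changing the product structure by an
isotopy of $F$ fixing $F\cap K$, we have $\Omega\cap\Omega_1=\emptyset$. Set
\begin{align*}
C'&=D_1\cup\big(\overline{F\setminus\Omega_1}\times[-1,0]\big)
\cup\big(\Omega\times[0,1]\big)\cup\Lambda,\\
D'&=D\cup\big(\overline{F\setminus\Omega}\times[0,1]\big)
\cup\big(\Omega_1\times[-1,0]\big)\cup\Lambda_1.
\end{align*}
In each line the second term is a collar on part of the boundary of the first,
and the third term lengthens the handles in the fourth. Thus $C'$ and $D'$ are
bodies of the stated form. Their common positive boundary $H'$ satisfies
$\chi(H')=\chi(H)+\chi(H_1)-\chi(F)$ and
$|H'\cap K|=|H\cap K|+|H_1\cap K|-|F\cap K|$. Hence the net genus and net
extent are unchanged.
\end{proof}

\begin{pro}
\label{pro:single}
Let $\hh$ be a multiple bridge surface for $K$, and $H_0$ any of its thick
surfaces. Then $K$ has a $(g(\hh),b)$ position with $b\le e(\hh)+1-g(H_0)$.
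\end{pro}

\begin{proof}
Root the tree at $H_0$. For a thick surface $H\ne H_0$, let $F_H$ be the
adjacent thin surface in the direction of the root, and $C_H$ the body between
$H$ and $F_H$. Then
\begin{equation}
\label{eq:genus}
g(\hh)=g(H_0)+\sum_{H\ne H_0}\big(g(H)-g(F_H)\big).
\end{equation}

We first note that a ghost arc can be removed at the cost of one unit of net
extent. By Lemma~\ref{lem:normal} the arc runs through a single cored handle
$D^2\times[-1,1]$. Let $N\subset D^2$ be a thin neighborhood of a radius, and
transfer $N\times[-\epsilon,\epsilon]$ to the body on the other side of the
thick surface. That body gains a ball piece, attached by an empty handle. The
two ends of the old handle are absorbed into the product pieces, and its middle
becomes an empty handle. The thick surface keeps its genus and meets $K$ in two
more points. No ghost arc is created.

Now treat the thick surfaces $H\ne H_0$ one at a time, beginning with those
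farthest from the root. When the turn of $H$ comes, all thick surfaces beyond
it have been merged into it. So $C_H$ has become a body $C^*$ with
$\partial_-C^*=F_H$, and the opposite body has empty negative boundary. Remove
all ghost arcs of $C^*$, and apply Lemma~\ref{lem:amalgamate} along $F_H$.

\medskip
\noindent{Claim.} $C^*$ has at most $g(H)-g(F_H)$ ghost arcs, where $g(H)$ is
the genus of the original thick surface.

\begin{proof}[Proof of Claim.]
Let $\Gamma$ be the graph whose vertices are the pieces of $C_H$ and whose
edges are its handles. Its first Betti number is $g(H)$ minus the total genus
of $\partial_-C_H$, and so is at most $g(H)-g(F_H)$.

By Lemma~\ref{lem:amalgamate}, $C^*$ arises from $C_H$ by substituting bodies
for the product pieces other than the one at $F_H$, and by attaching further
material along empty handles. A ghost arc of $C^*$ cannot enter this further
material. It begins and ends in the product piece at $F_H$, and it leaves a
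piece of $C_H$, or the body substituted for it, only through a cored handle of
$C_H$. It therefore traces a non-empty closed path in $\Gamma$. A cored handle
carries only one strand, so no such path repeats an edge, and the paths of
different ghost arcs share no edge. These paths are linearly independent in
$H_1(\Gamma;\ZZ_2)$, which proves the claim.
\end{proof}

At the end there is a single thick surface, of genus $g(\hh)$. Say it meets $K$
in $2b$ points. By the claim and~(\ref{eq:genus}),
$$g(\hh)-1+b\le e(\hh)+g(\hh)-g(H_0).$$
Its two bodies have no product pieces. By Lemma~\ref{lem:normal}, either they
can be described without cored handles, or $b=0$ and $K$ is a core of one of
them. In both cases we have a $(g(\hh),b)$ position.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positions}]
Apply Proposition~\ref{pro:tt} to $\#_{i=1}^nK_i$. Consider a prime factor,
whose multiple bridge surface has net genus $g$ and net extent $e\ge1$. If
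$g=0$, Proposition~\ref{pro:single} and (P1) give a $(0,e+1)$ position. If
$g\ge1$, some thick surface has positive genus; taking it as $H_0$ gives a
$(g,e)$ position. Let $g_i$ and $e_i$ be the sums of $g$ and of $e$ over the
prime factors of $K_i$. By (P2), $K_i$ has a $(g_i,e_i+1-\nu_i)$ position,
where $\nu_i$ is the number of these factors with $g\ge1$. Since $\nu_i\ge1$
whenever $g_i\ge1$, the theorem follows from (P1).
\end{proof}

\section{Calculating $t(K(k,m))$.}
\label{sec:knots}

We obtain upper bounds by counting 2-handles. For a compact 3-manifold $Y$ and
a compact subsurface $A\subset\partial Y$, let $h(Y,A)$ be the least number of
2-handles needed to build $Y$ from a collar of $A$ using handles of index $0$,
$1$ and $2$. We call this the \emph{cost} of attaching $Y$ along $A$, and write
$h(Y)=h(Y,\emptyset)$. If $Y$ and $Z$ are glued along $A$, then
$h(Y\cup_AZ)\le h(Y)+h(Z,A)$. Recall that the exterior of a connected sum is
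obtained by gluing the exteriors of the summands along meridional annuli.

\begin{lem}
\label{lem:count}
\begin{enumerate}
\item $t(K)=h(E(K))$.
\item Let $W$ be the exterior of $b\ge1$ simultaneously boundary parallel arcs
in a handlebody $V$ of genus $g$. Let $A$ be the union of any of the $b$ annuli
around the arcs. Then $h(W,A)=0$ and $h(W,W\cap\partial V)\le g+b-1$.
\item Suppose $K$ is in a $(g,b)$ position, $b\ge1$, and $A$ is the union of
some of the annuli around the arcs in one handlebody. Then
$h(E(K),A)\le g+b-1$.
\end{enumerate}
\end{lem}

\begin{proof}
A minimal genus Heegaard splitting presents $E(K)$ as a handlebody with $t(K)$
2-handles attached. Conversely, given a decomposition with $h$ 2-handles, attach
the 0- and 1-handles first. They form a handlebody, of genus $h+1$ because
$\chi(E(K))=0$, and this gives a Heegaard splitting. This proves (1).

In (2), $W$ consists of collars of the $b$ annuli joined by $g+b-1$ 1-handles,
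and the collar of an annulus is a 0-handle and a 1-handle. Dually, $W$ is a
collar of $W\cap\partial V$ with $g+b-1$ 2-handles attached. Part (3) follows
from (2).
\end{proof}

In particular, adding a summand that has a $(0,2)$ or $(1,1)$ position raises
the tunnel number by at most one.

\medskip
\noindent{\bf The construction.} Fix $k\ge1$ and $m\ge3$. In the torus
$\TT=\mathbb{R}^2/\ZZ^2$ mark the points $p=(\frac34,\frac14)$ and
$q=(\frac14,\frac34)$, and consider the curves
$$a=\{x=0\},\quad a'=\{x=\tfrac12\},\quad c_1=\{y=0\},\quad
c_2=\{y=\tfrac13\}.$$
Let $\gamma$ be the arc from $p$ to $q$ that is the image of the segment from
$(\frac34,\frac14)$ to $(\frac54,\frac34)$. It misses $a'$ and $c_1$, and it
crosses each of $a$ and $c_2$ once.

Let $N$ be a thin annulus about $a$. Replacing $N$ by two disks turns $\TT$ into
a sphere $F$. Mark the centers of the disks, calling them $r$ (on the side near
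$p$) and $\ell$ (on the side near $q$). The two parts of $\gamma$ outside $N$
extend radially to arcs $\gamma_p$ from $p$ to $r$ and $\gamma_q$ from $q$ to
$\ell$. Let $\psi\colon F\to F$ be a half twist about $\gamma_p$. It preserves
$\gamma_p$, exchanges $p$ and $r$, and is the identity on $\gamma_q$ and $a'$.

We define blocks $B_1,\dots,B_k$, each containing a 1-manifold. For $B_j$, start
with $\TT\times[0,1]$ and the arcs $\{p,q\}\times[0,1]$.
\begin{itemize}
\item If $j>1$, attach a 2-handle along $N\times\{0\}$ and add its cocore to
the 1-manifold. If $j=1$, instead attach a solid torus along $\TT\times\{0\}$
so that $a'$ bounds a meridian disk, and add the arc obtained by pushing
$\gamma$ into the solid torus.
\item Do the same along $\TT\times\{1\}$, using a 2-handle if $j<k$ and a solid
torus if $j=k$.
\end{itemize}
Every boundary component of a block is a copy of $F$ with its four marked
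points. Glue the top of $B_j$ to the bottom of $B_{j+1}$ by $\psi$, for $j<k$.
Each block is a punctured $S^1\times S^2$, so the result is
$M_0=\#_k\,S^1\times S^2$.

The arcs form a single knot $K_0\subset M_0$. Indeed, the arcs $q\times[0,1]$
join up to one strand between the two solid tori. The strand that rises along
$p\times[0,1]$ in $B_j$ crosses the lower cocore of $B_{j+1}$ from $r$ to
$\ell$, then crosses the upper cocore of $B_j$ from $\ell$ to $r$, and then
rises along $p\times[0,1]$ in $B_{j+1}$.

Finally, cut every block along $\TT\times\{\frac12\}$ and reglue by
$$f=\tau_{c_1}^{\,m}\,\tau_{c_2}^{\,1-m},$$
where $\tau_c$ is the Dehn twist about $c$. The map $f$ fixes $p$ and $q$. If
the marked points are ignored, it is isotopic to $\tau_{c_1}$, so $a$ and $f(a)$
have intersection number one. Each block thus becomes a punctured $S^3$, and
$K_0$ becomes a knot in $S^3$. This knot is $K(k,m)$.

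\medskip
Let $X=E(K(k,m))$, and let $S$ be $\TT$ with small open disks about $p$ and $q$
removed. A 2-handle minus a neighborhood of its cocore is only a collar of its
attaching annulus. Hence
$$X=W_1\cup\dots\cup W_k\cup W_+.$$
Here $W_+$ is the exterior of the arc in the top solid torus, and $W_j$ is the
rest of $X\cap B_j$. For $j>1$ we have $W_j\cong S\times[0,1]$. The manifold
$W_1$ is the exterior of the arc in the bottom solid torus, enlarged by the
collar $S\times[0,1]$. We name the following meridional annuli in $\partial X$:
\begin{itemize}
\item $A_0\subset\partial W_1$, around the arc in the bottom solid torus;
\item $V_j\subset\partial W_j$, around $p\times[0,1]$;
\item $U_j=N\times\{0\}\subset\partial W_{j+1}$ and
$L_j=N\times\{1\}\subset\partial W_j$, for $j<k$.
\end{itemize}
They are consecutive along $\partial X$ in the order
$$A_0,\ V_1,\ U_1,\ L_1,\ V_2,\ U_2,\ L_2,\ \dots,\ V_k.$$
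The intersection $P_j=W_j\cap W_{j+1}$ is a four-holed sphere, and
\begin{equation}
\label{eq:bottom}
P_j\cup U_j=S\times\{0\}\subset\partial W_{j+1}.
\end{equation}

The next proof absorbs a summand by matching the annuli of its bridge position
with annuli of $\partial X$. This idea comes from the examples of Morimoto and
Kobayashi \cite{Mo2,Ko,Mo4}; see also \cite[Lemma~3.5]{Sc1}.

\begin{pro}
\label{pro:upper}
Let $K'$ be any knot, and let each of $J_1,\dots,J_{k-1}$ be trivial or a
2-bridge knot. Then
$$t(K'\#K(k,m)\#J_1\#\cdots\#J_{k-1})\le t(K')+k.$$
\end{pro}

\begin{proof}
Put $J_j$ in a $(0,2)$ position, which divides $\partial E(J_j)$ into two lower
and two upper annuli. Let $R_j$ be the union of $U_j$ with the adjacent halves
of $V_j$ and $L_j$. Glue $E(J_j)$ to $X$ along $R_j$, matching $U_j$ with an
upper annulus and the two halves with the two lower annuli. Glue $E(K')$ to $X$
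along $A_0$. The gluing annuli are disjoint, and the result is the exterior of
the connected sum. Assemble it in the order
$$E(K'),\ W_1,\ E(J_1),\ W_2,\ E(J_2),\ \dots,\ E(J_{k-1}),\ W_k,\ W_+,$$
and apply Lemma~\ref{lem:count}. The first term costs $t(K')$. The manifold
$W_1$ is attached along $A_0$, at no cost. Each $E(J_j)$ is attached along its
two lower annuli, at cost at most one. By~(\ref{eq:bottom}), $W_{j+1}$ is then
attached along all of $S\times\{0\}$, at no cost. Finally $W_+$ is attached
along $S$, at cost at most one. The total is at most $t(K')+(k-1)+1$.
\end{proof}

For the lower bound we use the homology of a finite cover. Write $b_1(Y)$ for
the dimension of $H_1(Y;\ZZ_2)$.

\begin{lem}
\label{lem:cover}
The exterior $X$ of $K(k,m)$ has a connected $m$-fold cover $\widetilde X$ in
which the meridian acts as a transposition and
$b_1(\widetilde X)\ge(m-5)k$.
\end{lem}

\begin{proof}
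We first construct a cover of the exterior $X_0$ of $K_0$ in $M_0$, using two
disjoint surfaces.

The annuli $a'\times[0,1]$ in the blocks, together with meridian disks of the
two solid tori, form a sphere $\Sigma\subset X_0$. The second surface $\Phi$ is
the union of the rectangles $\gamma\times[0,1]$, the two disks traced out by
pushing $\gamma$ into the solid tori, and, in each 2-handle, the radial
rectangle joining $\gamma\cap N$ to the cocore. These parts fit together
because $\psi$ preserves $\gamma_p\cup\gamma_q$. So $\Phi$ is a compact,
possibly non-orientable surface with $\partial\Phi=K_0$, and it misses
$\Sigma$. In each block, $c_1\times\{\frac12\}$ crosses $\Sigma$ once and misses
$\Phi$, while $c_2\times\{\frac12\}$ crosses each of $\Sigma$ and $\Phi$ once.

The meridian of $K_0$ meets $\Phi$ once, so it is non-zero in
$H_1(X_0;\ZZ_2)$. Therefore $b_1(X_0)=b_1(M_0)+1=k+1$. The sphere $\Sigma$ is
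non-separating, so the manifold $Y$ obtained by cutting $X_0$ along it has
$b_1(Y)=k$.

Let $\beta=(1\,2\,\cdots\,m)$ and $\sigma=(1\,2)$. Define a homomorphism $\rho$
from $\pi_1(X_0)$ to the symmetric group by reading $\beta^{\pm1}$ when a loop
crosses $\Sigma$, according to the direction, and $\sigma$ when it crosses
$\Phi$. This is well defined because the surfaces are disjoint and
$\sigma^2=1$. The meridian goes to a transposition. Each
$c_1\times\{\frac12\}$ goes to an $m$-cycle. Each $c_2\times\{\frac12\}$ goes to
a conjugate of $\beta^{\pm1}\sigma$, which is an $(m-1)$-cycle.

Let $\widetilde X_0$ be the corresponding connected $m$-fold cover. Cut it
along the $m$ spheres over $\Sigma$. The components correspond to the orbits of
$\sigma$, so $m-2$ of them are copies of $Y$. Since we cut along spheres, the
Mayer--Vietoris sequence shows that the direct sum of their first homology
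groups injects into $H_1(\widetilde X_0;\ZZ_2)$. Hence
$b_1(\widetilde X_0)\ge(m-2)k$.

Now $X$ is obtained from $X_0$ by Dehn surgery on the $2k$ curves
$c_i\times\{\frac12\}$. For one of these curves let $\mu$ be its meridian and
$\lambda$ a parallel curve in $\TT\times\{\frac12\}$. The surgery slope is
$\mu\lambda^{\pm m}$ for $c_1$ and $\mu\lambda^{\pm(m-1)}$ for $c_2$. We have
$\rho(\mu)=1$, and $\rho(\lambda)$ has order $m$ or $m-1$ respectively. So
$\rho$ kills all the surgery slopes, and it defines a connected cover
$\widetilde X$ of $X$.

The preimage of a surgery curve has one component for each orbit of
$\rho(\lambda)$, that is, one for $c_1$ and two for $c_2$. Thus $\widetilde X$
is obtained from $\widetilde X_0$ by removing $3k$ solid tori and gluing in
$3k$ solid tori. Removing a solid torus does not decrease $b_1$, and gluing one
in decreases it by at most one. Therefore $b_1(\widetilde X)\ge(m-2)k-3k$.
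\end{proof}

\begin{pro}
\label{pro:lower}
Let $k_1,\dots,k_s\ge1$, let $\kappa=\sum k_i$, and suppose $m>6\kappa$. Then
for any knot $J$,
$$t(K(k_1,m)\#\cdots\#K(k_s,m)\#J)\ge\kappa.$$
\end{pro}

\begin{proof}
Suppose two knot exteriors have connected $m$-fold covers $\widetilde X_1$ and
$\widetilde X_2$ in which the meridians act as transpositions. Over a
meridional annulus, each cover consists of $m-2$ annuli of degree one and one
annulus of degree two. So the covers can be glued to form a cover of the same
kind for the connected sum. By the Mayer--Vietoris sequence its $b_1$ is at
least
$$b_1(\widetilde X_1)+b_1(\widetilde X_2)-(m-1)+(m-2).$$
By Lemma~\ref{lem:cover} and induction, the group $G$ of
$K(k_1,m)\#\cdots\#K(k_s,m)$ has a subgroup of index $m$ that needs at least
$(m-5)\kappa-(s-1)$ generators.

Let $t$ be the tunnel number in the statement. The group of that knot is
generated by $t+1$ elements and maps onto $G$. By Schreier's formula, a subgroup
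of index $m$ in $G$ is generated by $mt+1$ elements. Hence
$mt\ge m\kappa-5\kappa-s\ge m\kappa-6\kappa>m(\kappa-1)$, and so $t\ge\kappa$.
\end{proof}

Together, Propositions~\ref{pro:upper} and~\ref{pro:lower} show that
\begin{equation}
\label{eq:exact}
t(K(k,m))=k\qquad\text{if } m>6k.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}.}
\label{sec:proof}

\noindent{\bf Part (1).} Put $t=t(\#_{i=1}^nK_i)$. In view
of~(\ref{eq:upper}), (\ref{eq:schirmer}) and \cite{SS1}, it remains to prove
that $T\le2t-1$.

Take $g_i$ and $e_i$ from Theorem~\ref{thm:positions}. By (P1), $t_i\le e_i$ if
$g_i=0$, and $t_i\le e_i+g_i-1$ if $g_i\ge1$. Let $\nu$ be the number of
indices with $g_i\ge1$. Summing gives
\begin{equation}
\label{eq:sum}
T\le\sum e_i+\sum g_i-\nu\le 2t+1-\nu.
\end{equation}
If $\nu\ge2$ we are done. Otherwise there is an index $j$ such that $g_i=0$ for
all $i\ne j$. Then
$$\sum_{i\ne j}t_i\le\sum_{i\ne j}e_i\le t-e_j\le t-1,$$
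while $t_j\le t$ by~(\ref{eq:schirmer}). Again $T\le 2t-1$.

\medskip
\noindent{\bf Part (2).} There are two cases.

\medskip
\noindent{\bf Case 1.} $t=T+j$ with $0\le j\le n-1$.

\medskip
Put $B=T+n$. Minsky, Moriah and Schleimer \cite[Theorem~4.2]{MMS} proved that
for any $g\ge2$ and $b\ge1$ there is a knot with $g(E(K))=g$ that has no
$(g-1,b)$ position. For $i\le j+1$, choose $K_i$ with $t(K_i)=t_i$ and with no
$(t_i,B)$ position. For $i>j+1$, let $K_i$ be a connected sum of $t_i$ torus
knots, each of bridge number greater than $B$.

Torus knots have $(1,1)$ positions, so each torus knot summand raises the tunnel
number by at most one. With \cite{SS1} this gives $t(K_i)=t_i$ for $i>j+1$.
With~(\ref{eq:upper}) applied to $K_1,\dots,K_{j+1}$, it gives
$t(\#_{i=1}^nK_i)\le T+j$.

Apply Theorem~\ref{thm:positions} to the list consisting of
$K_1,\dots,K_{j+1}$ and all the individual torus knots. Every number $e$ that it
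provides is at most $T+j\le B-1$. So each knot on the list has a $(g,B)$
position, where $g$ is the genus assigned to it. By (P1) and our choices,
$g\ge t_i+1$ for $K_i$ with $i\le j+1$, and $g\ge1$ for each torus knot.
Summing, $t(\#_{i=1}^nK_i)+1\ge T+j+1$, as required.

\medskip
\noindent{\bf Case 2.} $t=T-d$ with $1\le d\le\delta(Q)$.

\medskip
Fix $m>6T$. For $i\in Q$ let $K_i=K(t_i,m)$. For $i\notin Q$ let $K_i$ be a
connected sum of $t_i$ knots, each either a trefoil or $K(1,m)$, with exactly
$d$ trefoils used in all. This is possible because $d\le\sum_{i\notin Q}t_i$.

For $i\in Q$ we have $t(K_i)=t_i$ by~(\ref{eq:exact}). For $i\notin Q$, each of
the $t_i$ summands is non-trivial and raises the tunnel number by at most one,
by Lemma~\ref{lem:count} and Proposition~\ref{pro:upper}. So $t(K_i)=t_i$ by
\cite{SS1}.

The knot $\#_{i=1}^nK_i$ is a connected sum of $d$ trefoils and of knots
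$K(k_1,m),\dots,K(k_s,m)$, where
$$\sum_{l=1}^s k_l=T-d,\qquad\sum_{l=1}^s(k_l-1)=\sum_{i\in Q}(t_i-1)\ge d.$$
Distribute the trefoils so that $K(k_l,m)$ receives at most $k_l-1$ of them.
Applying Proposition~\ref{pro:upper} $s$ times gives
$t(\#_{i=1}^nK_i)\le T-d$. Proposition~\ref{pro:lower} gives the opposite
inequality. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{rmkk}
\label{rmk:equal}
Suppose that $n\geq2$, that all $t_i$ equal $u$, and that $n=(2u-1)s$ for an
integer $s$. Then the possible values of $t$ are exactly the integers from
$u^2s$ to $T+n-1$. They all occur, by Theorem~\ref{thm:main}~(2) with
$|Q|=us$. For the lower bound, use the notation of Part (1). If $\nu\le us$,
then $t\ge\sum e_i\ge\nu+(n-\nu)u\ge u^2s$. If $\nu>us$, then~(\ref{eq:sum})
gives $2t\ge T+us=2u^2s$.
\end{rmkk}

\section{Proof of Theorem~\ref{thm:prime}.}
\label{sec:prime}

Fix $k\ge2$ and $m>6k$, and let $K_1=K(k,m)$. By~(\ref{eq:exact}), $t(K_1)=k$.
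The sum of $K_1$ and $k-1$ trefoils has tunnel number at most $k$ by
Proposition~\ref{pro:upper}, so it has at most $k$ prime factors \cite{SS1}.
Hence $K_1$ is prime.

Let $K_2$ be the pretzel knot $P(6,3,\dots,3)$ with $k+1$ columns. Its standard
diagram is reduced, alternating and prime, so $K_2$ is prime by Menasco's
theorem \cite{Me}. The inequality $t(K_2)\ge k$ is a case of \cite{LM}, and can
be seen directly as follows. The number of half twists in each column is
divisible by three. So any colors on the $k+1$ arcs joining the tops of
adjacent columns extend to a Fox 3-coloring. This gives $3^{k+1}$ homomorphisms
from the knot group to the symmetric group on three letters that send meridians
to transpositions. The parity of the image of each element is prescribed and
the group has $t(K_2)+1$ generators, so there are at most $3^{t(K_2)+1}$ such
homomorphisms.

Turn the diagram so that the columns are horizontal and lie one above another,
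with the column of six half twists at the bottom. Level spheres between
consecutive columns meet $K_2$ in four points. They cut the exterior along
four-holed spheres $G_0,\dots,G_{k-1}$ into
$$E(K_2)=Z_0\cup Z_1\cup\dots\cup Z_k,\qquad Z_j\cap Z_{j+1}=G_j.$$
Both $Z_0$ and $Z_k$ are exteriors of two boundary parallel arcs in a ball. For
$0<j<k$, the layer $Z_j$ contains a column of three half twists, and its four
strands all run from bottom to top. Straighten one strand of the column and let
the other spiral around it. Then three strands are monotone, and the fourth
rises to a maximum, descends to a minimum, and rises again. Either strand of
the column can be taken as the fourth one, so we may assume that these
non-monotone strands join up to a single arc of $K_2$.

Let $A_j\subset\partial Z_j$ be a meridional annulus around the minimum. The
part of $Z_j$ below a level between the minimum and the maximum consists of
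collars of $G_{j-1}$ and $A_j$ joined by a 1-handle. The part above that level
adds one 2-handle. Thus
\begin{equation}
\label{eq:layer}
h(Z_j,G_{j-1}\sqcup A_j)\le1\qquad(0<j<k).
\end{equation}
The collar of $A_j$ is a solid torus, so also $h(Z_j,G_{j-1})\le1$. By
Lemma~\ref{lem:count}, $h(Z_0)=0$ and $h(Z_k,G_{k-1})\le1$. Hence
$t(K_2)\le k$, and therefore $t(K_2)=k$.

Now use the notation of Section~\ref{sec:knots} for $X=E(K_1)$, and glue
$E(K_2)$ to $X$ along the annulus
$$A_0\cup(V_1\cup U_1\cup L_1)\cup\dots\cup(V_{k-1}\cup U_{k-1}\cup L_{k-1}).$$
Match $V_j\cup U_j\cup L_j$ with the annulus around the non-monotone strand of
$Z_j$, so that $V_j$ rises from $G_{j-1}$, $U_j$ surrounds the maximum, and
$L_j$ passes through the minimum and rises to $G_j$. Match $A_0$ with the
annulus around the adjacent arc in $Z_0$. The result is $E(K_1\#K_2)$. Assemble
it in the order
$$W_1,\ Z_0,\ Z_1,\ W_2,\ Z_2,\ \dots,\ Z_{k-1},\ W_k,\ Z_k,\ W_+.$$

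The handlebody $W_1$ costs nothing, and neither does $Z_0$, which is attached
along $A_0$. For $0<j<k$, the layer $Z_j$ is attached along
$(G_{j-1}\cup V_j)\sqcup L_j$. This surface is isotopic in $\partial Z_j$ to
$G_{j-1}\sqcup A_j$, so the cost is at most one by~(\ref{eq:layer}).
By~(\ref{eq:bottom}), $W_{j+1}$ is then attached along all of $S\times\{0\}$, at
no cost. Each of $Z_k$ and $W_+$ costs at most one. Therefore
$$t(K_1\#K_2)\le(k-1)+2=k+1,$$
and Corollary~\ref{cor:two} gives equality. This completes the proof of
Theorem~\ref{thm:prime}. \qed

\end{document}
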